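\documentclass[a4paper,oneside]{amsart}
\usepackage{amssymb,dsfont}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\NN}{\mathbb N}
\newcommand{\TT}{\mathbb T}
\newcommand{\BB}{\mathbb B}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cP}{\mathcal P}
\newcommand{\cT}{\mathcal T}
\newcommand{\cN}{\mathcal N}
\newcommand{\cU}{\mathcal U}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fa}{\mathfrak a}
\newcommand{\bG}{\mathbf G}
\newcommand{\eps}{\varepsilon}
\newcommand{\ind}[1]{\mathds 1_{#1}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title[Discrete operators of Radon type]{$\ell^p(\ZZ^d)\to\ell^q(\ZZ^d)$ estimates for discrete operators of Radon type: Sharp exponents and sparse bounds}
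\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the $\ell^p\to\ell^q$ norms of discrete Radon averages along the canonical polynomial mapping of any degree in one or two variables, and of degree two in any number of variables. This proves the $\ell^p$-improving conjecture for the discrete moment curve, and it characterizes the boundedness of the corresponding fractional integrals. We also prove sparse bounds, in the optimal open range, for $r$-variations of the averages and of the truncated singular integrals.
\end{abstract}

\maketitle

\section{Introduction}

This article is about the integrability gained by discrete operators of Radon type, and about what this gain implies for their $r$-variations.

Fix integers $k\ge1$ and $n\ge2$. Let $\Gamma=\{\gamma\in\NN_0^k:1\le|\gamma|\le n\}$ and $d=|\Gamma|$, and let
\[
\cQ(y)=(y^\gamma:\gamma\in\Gamma):\ZZ^k\to\ZZ^d
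\]
be the canonical polynomial mapping. Every polynomial mapping of degree at most $n$ vanishing at the origin is a linear image of $\cQ$. For $k=1$ it is the moment curve $(y,y^2,\dots,y^n)$. With $\BB_N=\{y\in\ZZ^k:|y|\le N\}$ and $0<\lambda<1$, put
\begin{gather*}
M_Nf(x)=|\BB_N|^{-1}\sum_{y\in\BB_N}f(x-\cQ(y)),\qquad
T_Nf(x)=\sum_{y\in\BB_N\setminus\{0\}}f(x-\cQ(y))K(y),\\
I_\lambda f(x)=\sum_{y\ne0}f(x-\cQ(y))\,|y|^{-k\lambda}.
\end{gather*}
Here $K\in C^1(\RR^k\setminus\{0\})$ satisfies $|y|^k|K(y)|+|y|^{k+1}|\nabla K(y)|\le1$ and has integral zero over each annulus centered at the origin. The $r$-variation of a sequence is
\[
V_r(a_N:N\in\NN)=\sup_{N_0<\dots<N_J}\Big(\sum_{j=1}^J|a_{N_j}-a_{N_{j-1}}|^r\Big)^{1/r}.
\]

Mirek, Stein and Trojan \cite{MST} proved that the $r$-variations of $M_Nf$ and $T_Nf$ are bounded on $\ell^p$ for $1<p<\infty$ and $r>2$, just as in the continuous setting. Later developments are surveyed in \cite{M}. For estimates from $\ell^p$ to $\ell^q$ with $q>p$ the discrete exponents differ from the continuous ones, and finding them is a problem going back to Stein and Wainger \cite{SW1}. They are expressed through
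\[
D=\sum_{\gamma\in\Gamma}|\gamma|=ks,\qquad s=\binom{k+n}{k+1}.
\]
Testing $M_N$ on a box, and testing $M_N$ and its adjoint on a point mass, suggests that $\|M_N\|_{\ell^p\to\ell^q}$ has order $N^{-\omega(p,q)}$, where
\begin{equation}\label{eq:omega}
\omega(p,q)=\min\Big\{D\Big(\frac1p-\frac1q\Big),\ \frac kp,\ \frac k{q'}\Big\}.
\end{equation}
We show that this is correct precisely when
\begin{equation}\label{eq:cond}
(k-2)(n-2)\le2.
\end{equation}
This condition holds in every degree if $k=1$ or $k=2$, and for every $k$ if $n=2$. Our main results are as follows.

\begin{main}\label{thm:A}
Assume \eqref{eq:cond}. For $1\le p\le q\le\infty$, $\eps>0$ and $N\in\NN$,
\[
N^{-\omega(p,q)}\lesssim\|M_N\|_{\ell^p\to\ell^q}\lesssim_\eps N^{-\omega(p,q)+\eps}.
\]
One may take $\eps=0$ whenever the minimum in \eqref{eq:omega} is attained by only one of the three numbers. If \eqref{eq:cond} fails, then the upper bound is false for $p=2-1/s$ and $q=p'$.
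\end{main}

\begin{main}\label{thm:B}
Assume \eqref{eq:cond}, and let $0<\lambda<1$ and $1\le p,q\le\infty$. Then $I_\lambda$ is bounded from $\ell^p(\ZZ^d)$ to $\ell^q(\ZZ^d)$ if and only if
\begin{equation}\label{eq:frac}
\frac1p-\frac1q\ge\frac{k(1-\lambda)}D,\qquad\frac1q<\lambda,\qquad\frac1p>1-\lambda.
\end{equation}
\end{main}

The next two theorems hold for all $k$ and $n$. Let $D'=\sum_{\gamma\in\Gamma:\gamma_k=0}|\gamma|$ and
\begin{equation}\label{eq:sigma}
\sigma=\max\Big\{s,\Big\lceil\frac{D-D'+1}2\Big\rceil\Big\},\qquad
\cT=\Big\{(p,q):0<\sigma\Big(\frac1p-\frac1q\Big)<\min\Big\{\frac1p,\frac1{q'}\Big\}\Big\}.
\end{equation}
In the coordinates $(1/p,1/q)$ the set $\cT$ is the open triangle with vertices $(0,0)$, $(1,1)$ and $(\frac{\sigma}{2\sigma-1},\frac{\sigma-1}{2\sigma-1})$. We shall see that $\sigma=s$ exactly when \eqref{eq:cond} holds.

\begin{main}\label{thm:C}
If $(p,q)\in\cT$, then $\|M_N\|_{\ell^p\to\ell^q}\lesssim N^{-D(1/p-1/q)}$.
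\end{main}

A dyadic box of generation $u\in\NN_0$ is a set $I=\ZZ^d\cap\prod_\gamma[m_\gamma2^{u|\gamma|},(m_\gamma+1)2^{u|\gamma|})$ with $m\in\ZZ^d$. Let $I^*$ be the union of $I$ and its neighbors of the same generation. A family $\mathcal S$ of dyadic boxes is \emph{sparse} if there are disjoint sets $E_I\subseteq I$, $I\in\mathcal S$, with $|E_I|\ge|I|/2$. Write $\langle f\rangle_{p,E}=(|E|^{-1}\sum_E|f|^p)^{1/p}$.

\begin{main}\label{thm:D}
Let $S_N$ be $M_N$ or $T_N$, let $(p,q)\in\cT$ and $r>2$. For finitely supported $f$ and $g$,
\begin{equation}\label{eq:sparse}
\sum_{x\in\ZZ^d}V_r(S_Nf(x):N\in\NN)\,|g(x)|\le C_{p,q}\frac r{r-2}\sup_{\mathcal S\text{ sparse}}\sum_{I\in\mathcal S}|I|\langle f\rangle_{p,I^*}\langle g\rangle_{q',I^*}.
\end{equation}
If \eqref{eq:cond} holds, $p<q$ and $(p,q)$ is outside the closure of $\cT$, then \eqref{eq:sparse} is false for $S_N=M_N$.
\end{main}

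Since $\cT$ contains pairs $p<a<q$ for every $a\in(1,\infty)$, Theorem \ref{thm:D} contains the variational inequalities of \cite{MST} for $\cQ$. By \cite{BFP} it also gives them on $\ell^a(w)$ for $w\in A_{a/p}\cap RH_{(q/a)'}$, the weight classes being adapted to the boxes above.

Finally, no polynomial curve that spans its ambient space improves less than the moment curve does.

\begin{main}\label{thm:E}
Let $\cP=(\cP_1,\dots,\cP_{d_0})$ have linearly independent components $\cP_j\in\ZZ[y]$ of arbitrary degrees, with $\cP(0)=0$. Let $M_N^\cP$ be the average along $\cP$ and $s_0=d_0(d_0+1)/2$. For $1\le p\le q\le\infty$,
\[
\|M_N^\cP\|_{\ell^p\to\ell^q}\lesssim_{\cP,\eps}N^\eps\max\big\{N^{-s_0(1/p-1/q)},N^{-1/p},N^{-1/q'}\big\}.
\]
Up to $N^\eps$, this is the true order whenever one of the last two terms is the largest.
\end{main}

For $k=1$ the critical exponent in Theorem \ref{thm:A} is $p=2-1/D$, $q=p'$. The quadratic case was known; see \cite{HKLMY}, and \cite{DDL} for paraboloids. In higher degrees Han, Kova\v c, Lacey, Madrid and Yang \cite{HKLMY} used the Vinogradov mean value theorem to reach $p>2-2/(2D+1)$. Dendrinos, Hughes and Vitturi \cite{DHV}, who state the conjecture in the form \eqref{eq:omega}, approached from the other side and reached $p\le2-1/n$. To our knowledge the conjecture was open for every $n\ge3$. For $k=1$ and $n=2$, Theorem \ref{thm:B} results from \cite{SW1,SW2,O,IW}. Results for quadratic forms and partial results in higher degrees are due to Pierce \cite{P1,P2} and Kim \cite{K}. Sparse bounds were known for the cubic Hilbert transform \cite{CKL}, for the maximal function along the squares \cite{HLY}, and for singular Radon transforms in a restricted range \cite{AHR}. The corresponding continuous improving theorem is due to Christ \cite{C}.

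Let us describe the proofs. The usual way to use a mean value theorem is to put the multiplier of $M_N$ in $L^{2s}$ and apply the Hausdorff--Young inequality. This gives $1/p-1/q=1/(2s)$, whereas the critical value is $1/(2s-1)$. We work on the physical side instead. Given sets $E$ and $F$, join $x\in E$ to $x+\cQ(y)\in F$, and count closed walks of length $2s$ in this graph. A closed walk is determined by its first \emph{edge} and a solution of the Vinogradov system. Thus the number of edges appears on both sides of the resulting inequality, and cancelling it turns $2s$ into $2s-1$. Counting even cycles is classical in extremal graph theory \cite{BS}, and it is related to Christ's method of refinements \cite{C}, used for discrete operators in \cite{O,DHV}.

The mean value theorem costs a factor $N^\eps$. Removing such factors in a supercritical range is an idea of Bourgain \cite{B93}. We do it without estimating any singular series. We split the variable $y$ into progressions whose difference $L$ is almost as large as $N$. The operator then breaks into copies of $M_H$, with $H\simeq N/L$, acting on the cosets of a lattice. A dense set is equidistributed among these cosets for most $L$ without small prime factors, so only $H^\eps$ is lost.

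For Theorem \ref{thm:D} we follow the stopping time scheme of Lacey \cite{L}. The obstacle is that the Gauss sums destroy the smoothness on which this scheme relies. We replace them by an average $M_{2^u}$, a device found in \cite{B89} and \cite[Section 6]{MST}, and we take $2^u$ to be the \emph{stopping scale}. This average is positive, so it can be moved out of the variation, and it is improving by Theorem \ref{thm:C}. What remains has no Gauss sums and is controlled by the Ionescu--Wainger theorem.

Section \ref{sec:2} contains the inequality for closed walks, and Section \ref{sec:3} lists the results that we quote. Theorem \ref{thm:E} is proved in Section \ref{sec:4}, Theorem \ref{thm:C} in Section \ref{sec:5}, and Theorems \ref{thm:A} and \ref{thm:B} in Section \ref{sec:6}. Sections \ref{sec:7} and \ref{sec:8} are devoted to Theorem \ref{thm:D}.

\begin{remark}
Two problems are not solved here. When \eqref{eq:cond} fails we do not find the full range of Theorem \ref{thm:C}. The condition $1/p-1/q\le1/(D-D')$ is necessary by \eqref{eq:sub}, so our range is optimal on the line $q=p'$, up to the endpoint, if $D-D'$ is odd. Nor do we prove the conjecture of Stein and Wainger for a single monomial $y^n$. Proposition \ref{prop:walk} reduces it, off the critical line, to a weighted form of Hypothesis $K^*$ of Hooley.
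\end{remark}

\subsection{Notation}
We write $A\lesssim B$ if $A\le CB$, where $C$ may depend on $k$, $n$ and the exponents, and $A\simeq B$ if $A\lesssim B\lesssim A$. We put $e(t)=e^{2\pi it}$, and $\|t\|$ is the distance from $t$ to $\ZZ$. The operator with Fourier multiplier $\Theta$ is written $\Theta[f]$. For $z\in\RR^d$ let
\[
t^Az=(t^{|\gamma|}z_\gamma:\gamma\in\Gamma),\qquad\rho(z)=\max_{\gamma\in\Gamma}|z_\gamma|^{1/|\gamma|}.
\]
Then $\rho(x-z)$ is a metric, $\rho(\cQ(y))=|y|_\infty$, and the ball $B(x,t)=\{z\in\ZZ^d:\rho(z-x)\le t\}$ has $\simeq t^D$ points for $t\ge1$. Finally, $Y_N=[-N,N]^k\cap\ZZ^k$.

\section{Preliminaries}\label{sec:2}

\subsection{Closed walks}
In this section $\sigma$ is any positive integer.

\begin{proposition}\label{prop:walk}
Let $Y$ be a finite set and $\cP:Y\to\ZZ^{d_0}$. Suppose that for all $b_y\ge0$,
\begin{equation}\label{eq:restr}
\int_{\TT^{d_0}}\Big|\sum_{y\in Y}b_y\,e(\xi\cdot\cP(y))\Big|^{2\sigma}d\xi\le\mathbf R\sum_{y\in Y}b_y^{2\sigma}.
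\end{equation}
Then, with $p=2-1/\sigma$,
\[
\Big\|\sum_{y\in Y}f(\cdot-\cP(y))\Big\|_{\ell^{p'}}\le\mathbf R^{1/(2\sigma-1)}\|f\|_{\ell^p}.
\]
\end{proposition}

\begin{proof}
Let $f,g\ge0$ be finitely supported and $\Lambda=\sum_{x,y}g(x)f(x-\cP(y))$. Define
\[
a(x,y)=\big(g(x)f(x-\cP(y))\big)^{1/(2\sigma)},\qquad Uh(x)=\sum_{y\in Y}a(x,y)h(x-\cP(y)).
\]
Since $p/2=1-1/(2\sigma)$, we have $\Lambda=\ip{Uf^{p/2}}{g^{p/2}}$. The operator $U$ is a finite matrix, so
\[
\Lambda^{2\sigma}\le\operatorname{tr}\big((UU^*)^\sigma\big)\,\big(\|f\|_{\ell^p}\|g\|_{\ell^p}\big)^{p\sigma}.
\]
The trace is the sum of $\prod_{i=1}^\sigma a(x_i,y_i)a(x_{i+1},y_i')$ over all choices with
\[
x_{i+1}=x_i-\cP(y_i)+\cP(y_i'),\qquad x_{\sigma+1}=x_1.
\]
The labels must satisfy $\sum_i\cP(y_i)=\sum_i\cP(y_i')$. When they are fixed, each $x_i$ is a fixed translate of $x_1$. By H\"older's inequality the sum over $x_1$ is at most $\prod_ib_{y_i}b_{y_i'}$, where $b_y=\|a(\cdot,y)\|_{\ell^{2\sigma}}$. Summing over the labels gives the left side of \eqref{eq:restr}. Hence the trace is at most $\mathbf R\sum_yb_y^{2\sigma}=\mathbf R\Lambda$. As $p\sigma=2\sigma-1$, we obtain
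\[
\Lambda^{2\sigma-1}\le\mathbf R\big(\|f\|_{\ell^p}\|g\|_{\ell^p}\big)^{2\sigma-1},
\]
and the claim follows by duality.
\end{proof}

\subsection{Symmetries of the canonical mapping}
For $t\in\ZZ^k$ define an integer matrix $\Sigma_t$ by
\[
(\Sigma_tz)_\beta=\sum_{0\ne\gamma\le\beta}\binom\beta\gamma t^{\beta-\gamma}z_\gamma.
\]
The binomial theorem gives $\Sigma_t^{-1}=\Sigma_{-t}$ and, for $L\in\NN$,
\begin{equation}\label{eq:sym}
\cQ(t+Ly)=\cQ(t)+\Sigma_tL^A\cQ(y).
\end{equation}
Let $J_\sigma(N)$ be the number of solutions of
\begin{equation}\label{eq:vin}
\cQ(y_1)+\dots+\cQ(y_\sigma)=\cQ(y_1')+\dots+\cQ(y_\sigma')
\end{equation}
with all variables in $\{1,\dots,N\}^k$.

\begin{lemma}\label{lem:transl}
For $\cP=\cQ$ and $Y=Y_N$, inequality \eqref{eq:restr} holds with $\mathbf R=N^{-k}J_\sigma(3N)$.
\end{lemma}

\begin{proof}
Let $\nu(y)$ count the solutions of \eqref{eq:vin} in $Y_N$ with $y_1=y$. We have $\prod_ib_{y_i}b_{y_i'}\le\frac1{2\sigma}\sum_i(b_{y_i}^{2\sigma}+b_{y_i'}^{2\sigma})$. By symmetry the left side of \eqref{eq:restr} is therefore at most $\sum_y\nu(y)b_y^{2\sigma}$. By \eqref{eq:sym}, adding one vector $t\in\{N+1,\dots,2N\}^k$ to all variables preserves \eqref{eq:vin}. For fixed $y$, the vector $t$ can be read off from the first variable. Thus $N^k\nu(y)\le J_\sigma(3N)$.
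\end{proof}

\section{Further tools}\label{sec:3}

\subsection{Mean value theorems}
Let $D_j=j\binom{j+n}{j+1}$, so that $D_k=D$ and $D_{k-1}=D'$. The first theorem is due to Bourgain, Demeter and Guth \cite{BDG} and to Wooley \cite{W} for $k=1$, and to Guo and Zhang \cite{GZ} in general. The second is \cite[Theorem 1.1]{W}.

\begin{theorem}\label{thm:GZ}
For every $\sigma\in\NN$ and $\eps>0$,
\[
J_\sigma(N)\lesssim_\eps N^\eps\Big(N^{\sigma k}+\sum_{j=1}^kN^{(2\sigma-1)j+k-D_j}\Big).
\]
\end{theorem}

\begin{theorem}\label{thm:W}
For $\cP$ and $s_0$ as in Theorem \ref{thm:E},
\[
\int_{\TT^{d_0}}\Big|\sum_{|y|\le N}b_y\,e(\xi\cdot\cP(y))\Big|^{2s_0}d\xi\lesssim_{\cP,\eps}N^\eps\Big(\sum_{|y|\le N}|b_y|^2\Big)^{s_0}.
\]
\end{theorem}

\subsection{Two arithmetic facts}
The following is a special case of \cite[Lemma 4.5]{GT}.

\begin{lemma}\label{lem:GT}
There is $C_1=C_1(n)\ge1$ with the following property. Let $1\le j\le n$, $0<\alpha<1/2$, $0<\beta\le\alpha/4$ and $X\ge\alpha^{-C_1}$. If $\|L^j\xi\|\le\beta$ for at least $\alpha X$ integers $L\in[1,X]$, then $\|v\xi\|\lesssim\alpha^{-C_1}\beta X^{-j}$ for some positive integer $v\lesssim\alpha^{-C_1}$.
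\end{lemma}

By the fundamental lemma of the sieve \cite[Theorem 2.5]{HR}, there is $C_0$ such that for $H\ge2$ and $X\ge H^{C_0}$ the set
\begin{equation}\label{eq:rough}
\cU=\{L\in(X,2X]\cap\ZZ:L\text{ has no prime factor}\le H\}
\end{equation}
has $\gtrsim X/\log H$ elements.

\subsection{Exponential sums}
The rest of this section is used only for Theorem \ref{thm:D}. Let $\fm_N$ be the multiplier of $S_N$. According as $S_N$ is $M_N$ or $T_N$, let $\Phi_t(\theta)$ be
\[
|\{|y|\le t\}|^{-1}\int_{|y|\le t}e(\theta\cdot\cQ(y))\,dy\quad\text{or}\quad\mathrm{p.v.}\int_{|y|\le t}e(\theta\cdot\cQ(y))K(y)\,dy.
\]
For a rational point $b\in\TT^d$ with least common denominator $v$, let $G(b)=v^{-k}\sum_{y\in\{1,\dots,v\}^k}e(b\cdot\cQ(y))$. There is $\delta=\delta(k,n)\in(0,1/4)$ such that the following hold for $t\le t'\le2t$ and $N\le N'\le2N$.
\begin{enumerate}
\item[(E1)] $|G(b)|\lesssim v^{-\delta}$. For the averages, $|\fm_N(b)-G(b)|\lesssim v/N$.
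\item[(E2)] $|\partial_t\Phi_t|\lesssim1/t$ and $|\Phi_{t'}(\theta)-\Phi_t(\theta)|\lesssim\min\{1,(t\rho(\theta))^{-\delta}\}$. For the averages, $\Phi_t$ itself obeys the last bound.
\item[(E3)] If $v\le N^{1/10}$ and $|N^A\theta|_\infty\le N^{1/4}$, then
\[
|(\fm_{N'}-\fm_N)(b+\theta)-G(b)(\Phi_{N'}-\Phi_N)(\theta)|\lesssim N^{-1/2}.
\]
\item[(E4)] If $2\le R\le N^\delta$ and there is no $b$ with $v\le R$ and $|N^A(\xi-b)|_\infty\le R$, then $|(\fm_{N'}-\fm_N)(\xi)|\lesssim R^{-\delta}\log N$.
\end{enumerate}
For (E1)--(E3) see \cite[Sections 3, 4 and 6]{MST}. Property (E4) is Weyl's inequality \cite[Theorem A.1]{MSZ}, combined with Dirichlet's principle as in \cite[Section 5.1]{MST}.

\subsection{Continuous estimates and transference}
For $1<p<\infty$, $r>2$ and every increasing sequence $(t_j)$,
\begin{align}
\|V_r(\Phi_t[f]:t>0)\|_{L^p(\RR^d)}&\lesssim\frac r{r-2}\|f\|_{L^p},\label{eq:contV}\\
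\Big\|\Big(\sum_j|(\Phi_{t_{j+1}}-\Phi_{t_j})[f]|^2\Big)^{1/2}\Big\|_{L^p(\RR^d)}&\lesssim\|f\|_{L^p}.\label{eq:contS}
\end{align}
The first estimate is in \cite[Appendix A]{MST}. For the second, split each increment into at most two pieces lying in single dyadic intervals and one piece between powers of two. The former are controlled by the short $2$-variation estimates of that appendix. The latter are controlled by Khinchine's inequality and the uniform bounds \cite{DR} for $\sum_ma_m(\Phi_{2^{m+1}}-\Phi_{2^m})$ with $|a_m|\le1$.

We use two transference theorems. The first is \cite[Corollary 2.1]{MSW}. If a multiplier $\Theta$ with values in a finite-dimensional normed space is supported in $[-\frac1{2W},\frac1{2W}]^d$, then the norm of $\sum_{b\in W^{-1}\ZZ^d}\Theta(\xi-b)$ on $\ell^p$ is at most a constant times that of $\Theta$ on $L^p$. The second is the theorem of Ionescu and Wainger \cite{IW}, in the form of \cite[Theorem 2.1]{MSZ}.

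\begin{theorem}\label{thm:IW}
Let $\tau>0$. For large $R$ there are sets of integers $P_R$, increasing with $R$, such that $\{1,\dots,R\}\subseteq P_R\subseteq[1,e^{R^\tau}]$ and $\operatorname{lcm}P_R\le3^R$, with the following property. Let $\mathcal R_R\subset\TT^d$ consist of the rational points with denominator in $P_R$. Suppose that a Hilbert space valued multiplier $\Theta$ is supported in $e^{-R^\tau}[-\frac12,\frac12]^d$ and has norm $O_p(1)$ on $L^p$ for all $1<p<\infty$. Then $\sum_{b\in\mathcal R_R}\Theta(\xi-b)$ has norm $O_{p,\tau}(\log R)$ on $\ell^p$ for all $1<p<\infty$.
\end{theorem}

\section{Endpoint estimates for averaging operators}\label{sec:4}

From now on $\sigma$ is given by \eqref{eq:sigma}, and $\kappa=1/(2\sigma-1)$. Since $D'=s(k^2-1)/(k+n)$, we have
\[
D-D'=s\,\frac{kn+1}{k+n}.
\]
Hence $D-D'\le2s-1$ if and only if $kn+1<2(k+n)$, which is \eqref{eq:cond}. So $\sigma=s$ exactly when \eqref{eq:cond} holds. For sets $E,F\subset\ZZ^d$ let
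\[
\Lambda_N(E,F)=|\{(x,y)\in E\times Y_N:x+\cQ(y)\in F\}|.
\]

\begin{proposition}\label{prop:apex}
For $p=2-1/\sigma$ we have $\|M_N\|_{\ell^p\to\ell^{p'}}\lesssim_\eps N^{-D\kappa+\eps}$. Moreover,
\begin{equation}\label{eq:apex}
\Lambda_N(E,F)\lesssim_\eps N^{k-D\kappa+\eps}(|E||F|)^{(1+\kappa)/2}.
\end{equation}
\end{proposition}

\begin{proof}
The number $D_j-D_{j-1}$ is the sum of $|\gamma|$ over the monomials in $y_1,\dots,y_j$ that contain $y_j$, so it increases with $j$. Thus
\[
D-D_j\le(k-j)(D-D')\le(k-j)(2\sigma-1).
\]
Also $\sigma k\le2\sigma k-D$, because $\sigma\ge s$. Theorem \ref{thm:GZ} therefore gives $J_\sigma(N)\lesssim N^{2\sigma k-D+\eps}$. By Lemma \ref{lem:transl} and Proposition \ref{prop:walk}, the operator $f\mapsto\sum_{y\in Y_N}f(\cdot-\cQ(y))$ has norm $\lesssim N^{k-D\kappa+\eps}$ from $\ell^p$ to $\ell^{p'}$. Both claims follow, since $1/p=(1+\kappa)/2$.
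\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:E}]
By Theorem \ref{thm:W} and H\"older's inequality, \eqref{eq:restr} holds with $s_0$ in place of $\sigma$ and $\mathbf R\lesssim N^{s_0-1+\eps}$. Proposition \ref{prop:walk} gives $\|M_N^\cP\|_{\ell^p\to\ell^{p'}}\lesssim N^{-1/p+\eps}$ for $p=2-1/s_0$. The mapping $\cP$ is boundedly many-to-one, so the norm from $\ell^1$ to $\ell^\infty$ is $O(N^{-1})$. The norms on $\ell^1$ and $\ell^\infty$ equal $1$. Interpolation between these four estimates gives the upper bound. The lower bounds $N^{-1/q'}$ and $N^{-1/p}$ come from applying $M_N^\cP$ and its adjoint to a point mass.
\end{proof}

\section{Scale invariant estimates for averaging operators}\label{sec:5}

We now remove the factor $N^\eps$. Let $C_1$ be as in Lemma \ref{lem:GT}, put $c=1/(20C_1)$, and assume $C_0\ge1$.

\subsection{Equidistribution in cosets}

\begin{lemma}\label{lem:cosets}
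Let $H$ be a sufficiently large integer, let $X=N/H\ge H^{C_0}$, and let $\cU$ be as in \eqref{eq:rough}. For $E\subset\ZZ^d$ of $\rho$-diameter at most $3N$, put
\[
W_E(L)=\max_{t\in\{0,\dots,L-1\}^k}|\{(x,x')\in E^2:x-x'\in\Sigma_tL^A\ZZ^d\}|.
\]
Then
\[
|\cU|^{-1}\sum_{L\in\cU}W_E(L)\lesssim X^{-D}|E|^2+H^{D-c}|E|.
\]
\end{lemma}

\begin{proof}
If $x-x'=\Sigma_tL^Aw$, then $L^Aw=\Sigma_{-t}(x-x')$. As $|t|_\infty\le N$, this gives $\rho(w)\le CH$. Choose a Schwartz function $\varphi\ge0$ with $\varphi\ge1$ on $\{\rho\le C\}$ and with Fourier transform supported in $[-1,1]^d$. The number of pairs is at most
\[
\int_{\TT^d}|\widehat{\ind E}(\xi)|^2\sum_{w\in\ZZ^d}\varphi(H^{-A}w)\,e(w\cdot L^A\Sigma_t^{\mathsf T}\xi)\,d\xi.
\]
By Poisson summation the inner sum is $O(H^D)$, and it vanishes unless
\begin{equation}\label{eq:res}
\Big\|L^{|\gamma|}\sum_{\beta\ge\gamma}\binom\beta\gamma t^{\beta-\gamma}\xi_\beta\Big\|\le H^{-|\gamma|}\quad\text{for all }\gamma\in\Gamma.
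\end{equation}
Let $\cU(\xi)$ be the set of $L\in\cU$ for which \eqref{eq:res} holds with some $t\in\{0,\dots,L-1\}^k$. We claim that
\begin{equation}\label{eq:claim}
|\cU(\xi)|>H^{-c}|\cU|\quad\Longrightarrow\quad\|\xi_\gamma\|\lesssim N^{-|\gamma|}\text{ for all }\gamma\in\Gamma.
\end{equation}
This suffices. The points $\xi$ on the right of \eqref{eq:claim} form a set of measure $O(N^{-D})$, which contributes $O(H^DN^{-D}|E|^2)$. The other points contribute $O(H^{D-c}|E|)$ by Plancherel's theorem.

We prove \eqref{eq:claim} by descending induction on $j=|\gamma|$, taking $\xi\in[-\frac12,\frac12)^d$. For $L\in\cU(\xi)$ the terms with $\beta\ne\gamma$ in \eqref{eq:res} are $O(X^{|\beta|}N^{-|\beta|})=O(H^{-j})$ by the inductive hypothesis. Hence
\begin{equation}\label{eq:Lj}
\|L^j\xi_\gamma\|\lesssim H^{-j}\quad\text{for }L\in\cU(\xi).
\end{equation}
For large $H$ the set $\cU(\xi)$ has density at least $H^{-2c}$ in $[1,2X]$. Lemma \ref{lem:GT} yields
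\[
\xi_\gamma=a/v+\theta,\qquad1\le v\lesssim H^{1/10},\qquad|\theta|\lesssim H^{1/10-j}X^{-j}.
\]
Fix $L\in\cU(\xi)$. Then $|L^j\theta|\lesssim H^{-9/10}$, so $\|L^ja/v\|\lesssim H^{-9/10}$, which is less than $1/v$. Thus $v$ divides $L^ja$. Since $v\le H$ is coprime to $L$, the number $a/v$ is an integer. Now \eqref{eq:Lj} gives $|L^j\theta|=\|L^j\xi_\gamma\|\lesssim H^{-j}$. Therefore $\|\xi_\gamma\|\lesssim N^{-j}$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:C}}
We first show that for $0<\eps<\kappa$,
\begin{equation}\label{eq:rwt}
\Lambda_N(E,F)\lesssim_\eps N^k\alpha^{\kappa-\eps}(|E||F|)^{1/2},\qquad\text{where }\alpha=N^{-D}(|E||F|)^{1/2}.
\end{equation}
Partition $\ZZ^d$ into boxes with sides $N^{|\gamma|}$. The part of $E$ in one box interacts only with the part of $F$ in that box and its neighbors. The exponent of $|E||F|$ in \eqref{eq:rwt} is at least $1/2$, so the local estimates can be summed by the Cauchy--Schwarz inequality. We may thus assume that $E$ and $F$ are nonempty and have diameter at most $3N$. Then $\alpha\lesssim1$ and $|E|,|F|\gtrsim\alpha^2N^D$.

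Choose an integer $H\simeq\alpha^{-2/c}$ that is large enough for Lemma \ref{lem:cosets}. If $N<H^{C_0+1}$, then $N$ is bounded by a fixed power of $\alpha^{-1}$, up to a constant, and \eqref{eq:rwt} follows from \eqref{eq:apex}.

Suppose that $N\ge H^{C_0+1}$. We have $H^{D-c}\lesssim\alpha^2H^D\lesssim X^{-D}|E|$, and likewise for $F$. By Lemma \ref{lem:cosets} and Markov's inequality there is $L\simeq X$ such that
\begin{equation}\label{eq:goodL}
W_E(L)\lesssim X^{-D}|E|^2,\qquad W_F(L)\lesssim X^{-D}|F|^2.
\end{equation}
Each $y\in Y_N$ equals $t+Ly'$ with $t\in\{0,\dots,L-1\}^k$ and $y'\in Y_{2H}$. For fixed $t$, let $z$ run over representatives of the cosets of $\Sigma_tL^A\ZZ^d$, and put
\[
E_{t,z}=\{w:z+\Sigma_tL^Aw\in E\},\qquad F_{t,z}=\{w:z+\cQ(t)+\Sigma_tL^Aw\in F\}.
\]
By \eqref{eq:sym} and \eqref{eq:apex}, for any $\eps'>0$,
\[
\Lambda_N(E,F)\le\sum_t\sum_z\Lambda_{2H}(E_{t,z},F_{t,z})\lesssim H^{k-D\kappa+\eps'}\sum_t\sum_z(|E_{t,z}||F_{t,z}|)^{(1+\kappa)/2}.
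\]
Note that $\sum_z|E_{t,z}|=|E|$ and $\sum_z|E_{t,z}|^2\le W_E(L)$. H\"older's inequality and \eqref{eq:goodL} give
\[
\sum_z|E_{t,z}|^{1+\kappa}\le|E|^{1-\kappa}W_E(L)^\kappa\lesssim X^{-D\kappa}|E|^{1+\kappa},
\]
and the same holds for $F$. There are $O(X^k)$ values of $t$, and $HX=N$. By the Cauchy--Schwarz inequality in $z$,
\[
\Lambda_N(E,F)\lesssim H^{\eps'}N^{k-D\kappa}(|E||F|)^{(1+\kappa)/2}=H^{\eps'}N^k\alpha^\kappa(|E||F|)^{1/2}.
\]
Taking $\eps'=c\eps/2$ proves \eqref{eq:rwt}.

Inequality \eqref{eq:rwt} says that $M_N$ is of restricted weak type $(p,p')$, with constant $O(N^{-D(2/p-1)})$, for every $2-1/\sigma<p<2$. The off-diagonal Marcinkiewicz theorem \cite[Theorem 1.4.19]{G} gives the strong type in the same open range. Interpolating with the trivial bounds on $\ell^1$ and $\ell^\infty$ covers $\cT$. \qed

\section{Sharp estimates for averages and fractional integrals}\label{sec:6}

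\subsection{Proof of Theorem \ref{thm:A}}
The lower bound follows by applying $M_N$ to $\ind{B(0,2N)}$, and $M_N$ and its adjoint to $\ind{\{0\}}$. Next, let $f$ be the indicator of those $z\in B(0,2N)$ with $z_\gamma=0$ whenever $\gamma_k\ne0$. The terms with $y_k=0$ show that $M_Nf\gtrsim N^{-1}$ at $\gtrsim N^{D'}$ points. Hence
\begin{equation}\label{eq:sub}
\|M_N\|_{\ell^p\to\ell^q}\gtrsim N^{-1-D'(1/p-1/q)}.
\end{equation}
Let $p=2-1/s$ and $q=p'$. Then all three numbers in \eqref{eq:omega} equal $D/(2s-1)$. If \eqref{eq:cond} fails, then $D-D'>2s-1$, and \eqref{eq:sub} exceeds $N^{-\omega(p,q)}$ by a power of $N$.

Now assume \eqref{eq:cond}. Proposition \ref{prop:apex} is the upper bound at this point $(p,q)$. The upper bound is trivial for $(1/p,1/q)=(0,0)$, $(1,1)$ and $(1,0)$. The function $\omega$ is affine in $(1/p,1/q)$ on each of the three triangles spanned by our point and two of these corners. Interpolation gives the upper bound everywhere.

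It remains to remove $\eps$. If $p=q$, $p=1$ or $q=\infty$, then the norm is $1$, $|\BB_N|^{-1/q'}$ or $|\BB_N|^{-1/p}$ respectively. Let $1<p<q<\infty$. If the first number in \eqref{eq:omega} is the unique minimum, Theorem \ref{thm:C} applies. By duality we are left with the open region where $k/q'$ is the unique minimum. By the Marcinkiewicz theorem it suffices to prove there that
\begin{equation}\label{eq:outer}
\|M_N\ind E\|_{\ell^q}\lesssim N^{-k/q'}|E|^{1/p}.
\end{equation}

If $|E|>N$, take $p_1>p$ with $(p_1,q)$ in the same region, and use the upper bound at $(p_1,q)$ with $\eps=1/p-1/p_1$. Since $N^\eps\le|E|^\eps$, this gives \eqref{eq:outer}.

Suppose that $|E|\le N$. For $z\ne0$ the equation $\cQ(y)-\cQ(y')=z$ has $O(N^{k-1})$ solutions in $\BB_N$. Indeed, it determines $y-y'\ne0$, and if $y_i\ne y_i'$, then $y_i^2-y_i'^2$ determines $y_i'$. So the integer valued function $h=|\BB_N|M_N\ind E$ satisfies
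\[
0\le h\le|E|,\qquad\textstyle\sum h^2\lesssim N^k|E|+N^{k-1}|E|^2\lesssim N^k|E|.
\]
Thus $\sum h^q\lesssim N^k|E|^{\max\{1,q-1\}}$. In our region $q/p\ge1$ and $q/p>q/q'=q-1$, so \eqref{eq:outer} follows. \qed

\subsection{Proof of Theorem \ref{thm:B}}
Testing $I_\lambda$ on $\ind{B(0,2N)}$ gives the first condition in \eqref{eq:frac}. Testing $I_\lambda$ and its adjoint on $\ind{\{0\}}$ gives the other two.

Conversely, assume \eqref{eq:frac}. For $f\ge0$,
\[
I_\lambda f\lesssim\sum_{j\ge0}2^{jk(1-\lambda)}M_{2^j}f.
\]
If the first inequality in \eqref{eq:frac} is strict, then $\omega(p,q)>k(1-\lambda)$, and the series converges by Theorem \ref{thm:A}.

If it is an equality, then the other two conditions say that $(p,q)\in\cT$. For small $\beta>0$, apply Theorem \ref{thm:C} at the two points $(1/p\pm\beta,1/q\mp\beta)$. For finite sets $E$ and $F$ we get
\[
2^{jk(1-\lambda)}\ip{M_{2^j}\ind E}{\ind F}\lesssim|E|^{1/p}|F|^{1/q'}\min_\pm\big(2^{-2jD}|E||F|\big)^{\pm\beta}.
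\]
The minima have a bounded sum over $j$. Hence $I_\lambda$ is of restricted weak type at every point of the open segment $\cT\cap\{1/p-1/q=k(1-\lambda)/D\}$. The Marcinkiewicz theorem along this segment finishes the proof. \qed

\section{Variation estimates on major and minor arcs}\label{sec:7}

In this section and the next, $r>2$ is fixed. Each estimate below uses \eqref{eq:contV} at most once, and we suppress the resulting factor $r/(r-2)$. The methods of this section are those of \cite{MST,MSZ}. The point is to have explicit dependence on the level $R$.

Fix $0<\tau<\delta/8$ and the integer $\nu=\lceil\delta/(2\tau)\rceil$. Implicit constants may depend on $\tau$. Let
\[
\cN=\{\lfloor2^m(1+im^{-\nu})\rfloor:m\ge1,\ 0\le i<m^\nu\}.
\]
Let $R$ be a power of two, large in terms of $\tau$, and put
\[
w_R=\lceil5R^\tau\rceil,\qquad u_R=10(d+2)w_R.
\]
Take a smooth $\eta$ with $\ind{[-1/4,1/4]^d}\le\eta\le\ind{[-1/2,1/2]^d}$, and let $\eta_R(\theta)=\eta(2^{w_R}\theta)$. For a multiplier $\Theta$ on $\RR^d$ define
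\[
\Theta^{\sharp}(\xi)=\sum_{b\in\mathcal R_R}(\Theta\eta_R)(\xi-b),\qquad\bG(\xi)=\sum_{b\in\mathcal R_R}G(b)\eta_R\big(\tfrac12(\xi-b)\big).
\]
In each sum the terms have disjoint supports, and
\[
\Theta^\sharp\bG=\sum_{b\in\mathcal R_R}G(b)(\Theta\eta_R)(\cdot-b).
\]

\subsection{The model without Gauss sums}

\begin{lemma}\label{lem:model}
For $1<p<\infty$,
\[
\|V_r(\Phi_N^\sharp[f]:N\in\cN,\ N\ge2^{u_R})\|_{\ell^p}\lesssim(\log R)^2\|f\|_{\ell^p}.
\]
\end{lemma}

\begin{proof}
There are $O(R^{\nu+1})$ elements of $\cN$ below $2^{6R}$. By the Rademacher--Menshov inequality \cite[Lemma 2.1]{MST}, the variation over them is bounded by $O(\log R)$ square functions of increments along increasing sequences. Each has norm $O(\log R)$ by \eqref{eq:contS} and Theorem \ref{thm:IW}.

For $N\ge2^{6R}$ we replace $\eta_R$ by $\zeta(\theta)=\eta(2^{3R}\theta)$. Let $N<N'$ be consecutive in $\cN$, and consider
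\[
\sum_{b\in\mathcal R_R}\big((\Phi_{N'}-\Phi_N)(\eta_R-\zeta)\big)(\xi-b).
\]
On the support of $\eta_R-\zeta$ we have $N\rho(\theta)\gtrsim N^{1/2}$, so this multiplier is $O(N^{-\delta/2})$ by (E2). It has norm $O(\log R)$ on every $\ell^p$ by Theorem \ref{thm:IW}. By interpolation these errors are summable over $N\in\cN$.

Finally, with $W=\operatorname{lcm}P_R\le3^R$,
\[
\sum_{b\in\mathcal R_R}(\Phi_N\zeta)(\xi-b)=\Big(\sum_{b\in W^{-1}\ZZ^d}(\Phi_N\zeta)(\xi-b)\Big)\Big(\sum_{b\in\mathcal R_R}\zeta\big(\tfrac12(\xi-b)\big)\Big).
\]
The variation associated with the first factor is bounded by \eqref{eq:contV} and the theorem from \cite{MSW}. The second factor has norm $O(\log R)$ by Theorem \ref{thm:IW}.
\end{proof}

\subsection{The error of the model}

\begin{lemma}\label{lem:tail}
We have
\begin{equation}\label{eq:tail}
\|V_r((\fm_N-\Phi_N^\sharp\bG)[f]:N\in\cN,\ N\ge2^{u_R})\|_{\ell^2}\lesssim R^{-\delta/8}\|f\|_{\ell^2}.
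\end{equation}
Also, with $N<N'$ running over consecutive elements of $\cN$,
\begin{equation}\label{eq:short}
\Big\|\Big(\sum_{N\ge2^{u_R}}V_1(S_tf:t\in[N,N']\cap\ZZ)^2\Big)^{1/2}\Big\|_{\ell^2}\lesssim R^{-\delta/8}\|f\|_{\ell^2}.
\end{equation}
\end{lemma}

\begin{proof}
If $N\simeq2^m$, then the $1$-variation in \eqref{eq:short} is dominated by the convolution of $|f|$ with a kernel of mass $O(m^{-\nu})$. So the left side is $\lesssim(\sum_{m\ge u_R}m^{-\nu})^{1/2}\|f\|_{\ell^2}$, which proves \eqref{eq:short}.

For \eqref{eq:tail}, put $\Delta_N\Phi=\Phi_{N'}-\Phi_N$ and
\[
\Delta_N^R=\sum_{b\in\mathcal R_R}G(b)(\eta_R\Delta_N\Phi)(\cdot-b).
\]
Let $R(N)\simeq(\log N)^{1/\tau}$ be the largest power of two with $2^{u_{R(N)}}\le N$. The increments of the sequence in \eqref{eq:tail} are
\begin{equation}\label{eq:tele}
\big(\fm_{N'}-\fm_N-\Delta_N^{R(N)}\big)+\sum_{R\le Z<R(N)}\big(\Delta_N^{2Z}-\Delta_N^Z\big),
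\end{equation}
where $Z$ runs over powers of two.

The first term is $O(R(N)^{-\delta}\log N)$. Indeed, if $|N^A(\xi-b)|_\infty\le N^{1/4}$ for some $b\in\mathcal R_{R(N)}$, then $\eta_{R(N)}(\xi-b)=1$ and (E3) applies. Otherwise we use (E4) for $\fm_{N'}-\fm_N$ and (E2) for $\Delta_N^{R(N)}$. The sum of these bounds over $N\in\cN$, $N\ge2^{u_R}$, is
\[
\lesssim\sum_{m\ge u_R}m^{\nu+1-\delta/\tau}\lesssim R^{3\tau-\delta/2}\le R^{-\delta/8}.
\]

For fixed $Z$, the corresponding term in \eqref{eq:tele} is present exactly when $N\ge2^{u_{2Z}}$. It equals
\[
\sum_{b\in\mathcal R_{2Z}\setminus\mathcal R_Z}G(b)(\eta_{2Z}\Delta_N\Phi)(\xi-b)+\sum_{b\in\mathcal R_Z}G(b)\big((\eta_{2Z}-\eta_Z)\Delta_N\Phi\big)(\xi-b).
\]
By (E1), the first sum is $(\Delta_N\Phi)^\sharp$, taken at level $2Z$, times a multiplier of size $O(Z^{-\delta})$ that does not depend on $N$. By Lemma \ref{lem:model} it contributes $O(Z^{-\delta}(\log Z)^2)$. The second sum is $O(N^{-\delta/2})$ by (E2), so it contributes $O(Z^{-1})$ after summation in $N$. Summing over $Z\ge R$ completes the proof.
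\end{proof}

\subsection{Replacing Gauss sums by an average}
Let $\mu_u$ be the multiplier of $M_{2^u}$, and define $\bG_u$ like $\bG$, with $\mu_u(b)$ in place of $G(b)$. For $u\ge u_R$, $b\in\mathcal R_R$ and $\theta\in\operatorname{supp}\eta_R$, property (E1) and the mean value theorem give
\begin{equation}\label{eq:Gu}
\|\bG-\bG_u\|_\infty\lesssim2^{-u/2},\qquad|(\bG_u-\mu_u)(b+\theta)|\lesssim\min\{1,2^u\rho(\theta)\}.
\end{equation}

\begin{lemma}\label{lem:factor}
For every even $L\in\NN$,
\begin{multline*}
\Big(\sum_{u\ge u_R}\big\|V_r\big((\Phi_N^\sharp(\bG-\mu_u))[f]:N\in\cN,\ N\ge2^{u+L}\big)\big\|_{\ell^2}^2\Big)^{1/2}\\
\lesssim(\log R)^2\big(2^{-u_R/2}+2^{-\delta L/4}\big)\|f\|_{\ell^2}.
\end{multline*}
\end{lemma}

\begin{proof}
The part $\bG-\bG_u$ is handled by \eqref{eq:Gu} and Lemma \ref{lem:model}. For the part $\bG_u-\mu_u$, let $f_v$ be the Fourier restriction of $f$ to the points $b+\theta$ with $b\in\mathcal R_R$, $\theta\in\operatorname{supp}\eta_R$ and $2^{-v-1}<\rho(\theta)\le2^{-v}$. By \eqref{eq:Gu},
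\[
\sum_u\Big\|(\bG_u-\mu_u)\Big[\sum_{v\ge u+L/2}f_v\Big]\Big\|_{\ell^2}^2\lesssim2^{-L}\|f\|_{\ell^2}^2,
\]
and Lemma \ref{lem:model} applies to these functions.

Now let $v<u+L/2$ and $m\ge u+L$. Put $F(t)=((\Phi_t-\Phi_{2^m})^\sharp(\bG_u-\mu_u))[f_v]$. Divide $[2^m,2^{m+1}]$ into $h=\lceil2^{\delta(m-v)}\rceil$ equal intervals with endpoints $t_i$. On $[2^m,2^{m+1}]$,
\[
V_2(F)\lesssim\Big(\sum_i|F(t_i)|^2\Big)^{1/2}+\Big(\sum_i\Big(\int_{t_i}^{t_{i+1}}|F'(t)|\,dt\Big)^2\Big)^{1/2}.
\]
By (E2) and Plancherel's theorem, the $\ell^2$ norm of the right side is $\lesssim2^{-\delta(m-v)/2}\|f_v\|_{\ell^2}$. Write $v=u+L/2-i$ and $m=u+L+j$. Take the $\ell^2$ norm in $u$, and then sum over $i\ge1$ and $j\ge0$. The result is $O(2^{-\delta L/4}\|f\|_{\ell^2})$.
\end{proof}

\section{Sparse estimates for averaging and truncated singular integral operators}\label{sec:8}

The main step is an estimate for the scales that lie above a stopping scale $\ell(x)$.

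\begin{proposition}\label{prop:key}
Let $(p,q)\in\cT$, and let $\ell:\ZZ^d\to[1,\infty)$ satisfy $|\ell(x)-\ell(z)|\le\rho(x-z)/4$. Suppose that $f$ and $g$ are supported in a set of at most $\fa$ points, that $\|f\|_{\ell^p}^p+\|g\|_{\ell^{q'}}^{q'}\lesssim\fa$, and that
\begin{equation}\label{eq:morrey}
\langle f\rangle_{p,B(x,t)}+\langle g\rangle_{q',B(x,t)}\lesssim1\quad\text{whenever }t\ge\ell(x).
\end{equation}
Then
\begin{equation}\label{eq:key}
\sum_xV_r(S_Nf(x):N\ge\ell(x))\,|g(x)|\lesssim\fa.
\end{equation}
\end{proposition}

\subsection{Reduction to bounded functions}
It suffices to prove \eqref{eq:key} with $H^\eps\fa$ on the right, for every $\eps>0$ and every pair in $\cT$, under the additional assumption that $|f|,|g|\le H$, where $H\ge2$.

To see this, choose $(p_1,q_1)\in\cT$ with $p_1<p$ and $q_1'<q'$. Let $f_0=f\ind{|f|\le2}$ and $f_i=f\ind{2^i<|f|\le2^{i+1}}$ for $i\ge1$, and define $g_j$ in the same way. For some $\beta>0$ we have $|2^{\beta i}f_i|^{p_1}\lesssim\ind{\operatorname{supp}f}+|f|^p$, and similarly for $g_j$. So $2^{\beta i}f_i$ and $2^{\beta j}g_j$ satisfy the hypotheses for $(p_1,q_1)$, with $\log H\lesssim i+j+1$. The pair $f_i,g_j$ therefore contributes $O(2^{-\beta(i+j)/2}\fa)$, which is summable.

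Fix $H$ and $\eps$, and assume $g\ge0$. Choose $R\simeq H^{24/\delta}$ and an even $L\simeq\log H$ with $2^{-\delta L/4}\le H^{-3}$. Choose $\tau$ so small that $u_0:=u_R\lesssim H^\eps$. Since $\|f\|_{\ell^2}\|g\|_{\ell^2}\le H^2\fa$, any term of size
\begin{equation}\label{eq:neg}
(\log H)^{O(1)}\big(R^{-\delta/8}+2^{-u_0/2}+2^{-\delta L/4}\big)\|f\|_{\ell^2}\|g\|_{\ell^2}
\end{equation}
is $O(\fa)$. We call such terms \emph{negligible}.

\subsection{Single scale estimates}
Write $A_m=M_{2^m}$. For $u\ge u_0$ let
\[
X_u=\{x:2^u\le\max\{\ell(x),2^{u_0}\}<2^{u+1}\},\qquad f^u=f\ind{X_u},\qquad g^u=g\ind{X_u},
\]
and let $X_u=\emptyset$ for $u<u_0$. The Lipschitz condition on $\ell$ has two consequences for $x\in X_u$ and $z\in X_v$:
\begin{equation}\label{eq:geo}
\begin{aligned}
&\rho(x-z)\le2^u&&\Longrightarrow\quad|u-v|\le1,\\
&m\ge u\text{ and }\rho(x-z)\le2^{m+1}&&\Longrightarrow\quad v\le m+1.
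\end{aligned}
\end{equation}

Let $\phi$ and $\psi$ be supported in $\{\ell\le2^{m+2}\}$, with $0\le\phi\le|f|$ and $0\le\psi\le g$. By \eqref{eq:morrey}, $\langle\phi\rangle_{p,I}\lesssim1$ for each dyadic box $I$ of generation $m$. Theorem \ref{thm:C} gives
\[
\|A_m\phi\|_{\ell^q}^q\lesssim\sum_I|I|\langle\phi\rangle_{p,I}^q\lesssim\|\phi\|_{\ell^p}^p.
\]
By duality, $\|A_m^*\psi\|_{\ell^{p'}}^{p'}\lesssim\|\psi\|_{\ell^{q'}}^{q'}$. By Young's inequality,
\begin{equation}\label{eq:single}
\ip{A_m\phi}\psi\lesssim\|\phi\|_{\ell^p}^p+\|\psi\|_{\ell^{q'}}^{q'}.
\end{equation}
The functions $h^u=A_u|f^u|$ and $A_u^*g^u$ are supported in $X_{u-1}\cup X_u\cup X_{u+1}$, by \eqref{eq:geo}. Hence
\begin{equation}\label{eq:smooth}
\sum_u\|h^u\|_{\ell^q}^q\lesssim\fa,\qquad\Big\|\sum_uA_u^*g^u\Big\|_{\ell^{p'}}^{p'}\lesssim\fa.
\end{equation}

The $1$-variation of $S_Nf$ over $2^{m-1}\le N\le2^m$ is $O(A_m|f|)$. So for $x\in X_u$,
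\begin{equation}\label{eq:split}
V_r(S_Nf(x):N\ge\ell(x))\lesssim\sum_{m:\ \ell(x)\le2^m\le2^{u+L}}A_m|f|(x)+V_r(S_Nf(x):N\ge2^{u+L}).
\end{equation}
If $\ell(x)\le2^m$, then $A_m|f|(x)$ depends only on the values of $f$ on $\{\ell\le2^{m+1}\}$. By \eqref{eq:single}, the terms with $m\le u_0$ contribute $O(u_0\fa)=O(H^\eps\fa)$ to \eqref{eq:key}. The other terms of the sum have $m=u+j$ with $0\le j\le L$.

\subsection{The estimate for large scales}
Consider the last term in \eqref{eq:split}. By \eqref{eq:short} we may restrict $N$ to $\cN$, with a negligible error. On $X_u$ we write
\[
\fm_N=(\fm_N-\Phi_N^\sharp\bG)+\Phi_N^\sharp(\bG-\mu_u)+\mu_u\Phi_N^\sharp.
\]
The first term gives a negligible contribution by \eqref{eq:tail}. So does the second, by Lemma \ref{lem:factor} and the Cauchy--Schwarz inequality in $u$.

Since $A_u$ is a positive operator, the variation of the third term is at most $A_u\mathcal V$, where
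\[
\mathcal V=V_r(\Phi_N^\sharp[f]:N\in\cN,\ N\ge2^{u_0}).
\]
By Lemma \ref{lem:model} and \eqref{eq:smooth},
\[
\sum_u\ip{A_u\mathcal V}{g^u}\le\|\mathcal V\|_{\ell^p}\Big\|\sum_uA_u^*g^u\Big\|_{\ell^{p'}}\lesssim(\log H)^2\fa.
\]

\subsection{The estimate for intermediate scales}
We may now assume $f\ge0$. Fix $0\le j\le L$ and put $g_m=g^{m-j}$. These functions have disjoint supports. It remains to show that
\begin{equation}\label{eq:mid}
\sum_m\ip{A_mf}{g_m}\lesssim(\log H)^3\fa.
\end{equation}
By \eqref{eq:geo}, only the pieces $f^u$ with $u\le m+1$ contribute to the $m$-th term. Those with $u\ge m-L$ contribute $O(L\fa)$ in total, by \eqref{eq:single}.

For the remaining pieces we use the multipliers associated with the averages. Put
\[
\mathbf A_m=\Phi_{2^m}^\sharp,\qquad\mathbf E_m=\mu_m-\mathbf A_m\bG.
\]
For $\phi\in\ell^2$, both $\mathbf A_m[\phi]$ and $\mathbf E_m[\phi]$ tend to zero in $\ell^2$. So their suprema are bounded by their variations, and Lemmas \ref{lem:model} and \ref{lem:tail} give, for $1<a<\infty$,
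\begin{equation}\label{eq:max}
\Big\|\sup_{m\ge u_0}|\mathbf A_m[\phi]|\Big\|_{\ell^a}\lesssim(\log R)^2\|\phi\|_{\ell^a},\qquad
\Big\|\sup_{m\ge u_0}|\mathbf E_m[\phi]|\Big\|_{\ell^2}\lesssim R^{-\delta/8}\|\phi\|_{\ell^2}.
\end{equation}

These operators are essentially local. The kernels of $\mathbf A_m$ and $\mathbf A_m\bG$ are bounded by $|\mathcal R_R|\le2^{(d+1)w_R}$ times the convolution of $|\mathcal F^{-1}\eta_R|$ with a probability measure on $\{\rho\le2^m\}$. It follows that the kernels of $\mathbf A_m$ and $\mathbf E_m$, restricted to $\{\rho>2^{m+1}\}$, have $\ell^1$ norm
\begin{equation}\label{eq:local}
\lesssim2^{(d+1)w_R}2^{3(w_R-m)}\le2^{-m}\qquad(m\ge u_0).
\end{equation}

Let $\mathbf T_m$ be $\mathbf A_m$ or $\mathbf E_m$, and let $\mathbf B$ be its maximal bound on $\ell^a$ from \eqref{eq:max}. We claim that if each $\phi^u$ is supported in $X_{u-1}\cup X_u\cup X_{u+1}$, then
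\begin{equation}\label{eq:trunc}
\sum_m\Big|\Big\langle\mathbf T_m\Big[\sum_{u<m-L}\phi^u\Big],g_m\Big\rangle\Big|\lesssim(L\mathbf B+2^{-u_0})\Big(\sum_u\|\phi^u\|_{\ell^a}^a\Big)^{1/a}\|g\|_{\ell^{a'}}.
\end{equation}
Indeed, write the inner sum as the sum over all $u$, minus the sum over $m-L\le u\le m+2$, minus the sum over $u>m+2$. For the first we use the maximal inequality. For the second we fix $m-u$ and use H\"older's inequality in $m$. By \eqref{eq:geo}, the third is supported at distance greater than $2^{m+1}$ from the support of $g_m$, so \eqref{eq:local} applies.

Now decompose
\[
A_mf^u=\mathbf E_m[f^u]+\mathbf A_m[h^u]+(\mathbf A_m(\bG-\bG_u))[f^u]+(\mathbf A_m(\bG_u-\mu_u))[f^u].
\]
We sum over $u<m-L$, pair with $g_m$, and sum over $m$.
\begin{itemize}
\item The first term is negligible, by \eqref{eq:trunc} with $a=2$.
\item The second term is $O(L(\log R)^2\fa)$, by \eqref{eq:trunc} with $a=q$ and \eqref{eq:smooth}.
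\item For fixed $u$, the third term is $O(2^{-u/2}(\log R)^2\|f\|_{\ell^2}\|g\|_{\ell^2})$, by \eqref{eq:Gu} and \eqref{eq:max}. The sum over $u\ge u_0$ is negligible.
\item The multiplier of the fourth term is $O(2^{-\delta(m-u)})$, by (E2) and \eqref{eq:Gu}. Apply the Cauchy--Schwarz inequality for fixed $m-u$, and sum over $m-u>L$. The result is negligible.
\end{itemize}
This proves \eqref{eq:mid}, and with it Proposition \ref{prop:key}. \qed

\subsection{Proof of Theorem \ref{thm:D}}
For a dyadic box $I$ of generation $u$, put
\[
\mathcal B(I)=\sum_{x\in I}V_r(S_Nf(x):N\le2^u)\,|g(x)|.
\]
We claim that there are disjoint dyadic boxes $I'\subsetneq I$, of total size at most $|I|/2$, such that
\begin{equation}\label{eq:rec}
\mathcal B(I)\le C|I|\langle f\rangle_{p,I^*}\langle g\rangle_{q',I^*}+\sum_{I'}\mathcal B(I').
\end{equation}
All quantities in \eqref{eq:rec} depend only on the restrictions of $f$ and $g$ to $I^*$. We may thus assume that both functions are supported in $I^*$ and that both averages equal $1$.

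Let $\Omega$ be the set of $x$ such that the average of $|f|^p+|g|^{q'}$ over some ball $B(x,t)$, $t\ge1$, exceeds a large constant. By the Hardy--Littlewood maximal theorem, $|\Omega|\le|I|/2$. Define
\[
\ell(x)=\max\{1,\tfrac14\operatorname{dist}_\rho(x,\Omega^c)\}.
\]
For $t\ge\ell(x)$ the ball $B(x,t)$ lies in a ball of radius $5t$ centered outside $\Omega$. So \eqref{eq:morrey} holds, and Proposition \ref{prop:key} applies with $\fa=|I^*|$.

Let $I'$ run over the maximal dyadic boxes in $I\cap\Omega$. If $I'$ has generation $u'$, then its parent meets $\Omega^c$, so $\ell\le2^{u'}$ on $I'$. We split the variation at $N=2^{u'}$ on $I'$, and note that $\ell=1$ outside $\Omega$. Then \eqref{eq:rec} follows from \eqref{eq:key}.

Iterating \eqref{eq:rec} produces a sparse family. The iteration stops because $\mathcal B$ vanishes on boxes of generation $0$. Cover the support of $g$ by boxes of generation $u$ and let $u\to\infty$. This proves \eqref{eq:sparse}.

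Finally, suppose that \eqref{eq:sparse} holds for $S_N=M_N$ and some $p<q$. Let $f=\ind{\{0\}}$, and let $g$ be the indicator of $\cQ(\BB_{2N}\setminus\BB_N)$. The left side of \eqref{eq:sparse} is $\gtrsim1$. Only boxes of generation $u$ with $2^u\gtrsim N$ contribute to the right side, and there are $O(1)$ of them for each $u$. Hence the right side is $O(N^{-D(1/p-1/q)+k/q'})$, and so $D(1/p-1/q)\le k/q'$. Taking instead $g=\ind{\{0\}}$ and $f$ the indicator of $-\cQ(\BB_{2N}\setminus\BB_N)$ gives $D(1/p-1/q)\le k/p$. Under \eqref{eq:cond} we have $\sigma=D/k$, so $(p,q)$ lies in the closure of $\cT$. \qed

\end{document}
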